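\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainth}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ab}{\mathfrak{a}_{\bullet}}
\newcommand{\cb}{\mathfrak{c}_{\bullet}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\hs}{e}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
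\DeclareMathOperator{\dv}{div}
\newcommand{\nvol}{\widehat{\vol}}

\begin{document}

\title[Existence of Normalized Volume Minimizers]{A Short Proof of the Existence of Normalized Volume Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blum proved that the normalized volume function of a klt singularity attains its infimum. We give a short proof of this theorem by showing that every minimizing sequence, scaled to have log discrepancy one, is Cauchy. The argument works for klt pairs over any algebraically closed field of characteristic zero, and it gives the uniqueness of the minimizer at the same time.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $(X,\Delta)$ be a klt pair of dimension $n\geq 1$ over an algebraically closed field of characteristic zero, and let $x\in X$ be a closed point with local ring $(R,\fm)$. We write $\Val_{X,x}$ for the space of real valuations of $K(X)$ centered at $x$. A valuation $v$ in this space has a log discrepancy $A(v)\in(0,+\infty]$ and a volume
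\[
\vol(v)=\lim_{t\to\infty}\frac{\ell(R/\fa_t(v))}{t^n/n!},
\qquad\text{where }\fa_t(v)\coloneqq\{f\in R\mid v(f)\geq t\}.
\]
Li \cite{Li} combined the two into the \emph{normalized volume}
\[
\nvol(v)\coloneqq A(v)^n\vol(v),
\]
which is declared to be $+\infty$ when $A(v)=+\infty$. This number does not change when $v$ is rescaled. Motivated by K-stability, Li conjectured that the infimum
\[
\la\coloneqq\inf_{v\in\Val_{X,x}}\nvol(v)
\]
is attained, and that the minimizer is unique up to scaling.

Existence was proved by Blum \cite{Blum} over uncountable fields. His proof combines Li's Izumi-type and properness estimates, a uniform approximation of volumes obtained from subadditivity of multiplier ideals, a generic limit of graded sequences of ideals, and the existence of valuations computing asymptotic log canonical thresholds. Xu \cite{Xu} found a second proof, which rests on the minimal model program and on Birkar's boundedness of complements \cite{Bir}. These are the two proofs that we know of; see the surveys \cite{Zhu,QiSurvey}. Uniqueness was proved later by Xu and Zhuang \cite{XZ}, and again by Blum, Liu, and Qi \cite{BLQ}.

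We show that the convexity behind the uniqueness theorem, once it is made quantitative, also yields existence. This gives one short proof of both statements.

\begin{mainth}
Let $x$ be a closed point of a klt pair $(X,\Delta)$ over an algebraically closed field of characteristic zero. Then there is a valuation $v^\ast\in\Val_{X,x}$ with $\nvol(v^\ast)=\la$, and it is unique up to scaling.
\end{mainth}

The Main Theorem of \cite{Blum} is the existence statement for $\Delta=0$ over an uncountable field. None of the ingredients listed above is used in our proof. Besides log resolutions and the basic properties of $A$, we quote two general results: the formula ``volume equals multiplicity'' (Theorem \ref{volmult}) and the Koll\'ar--Shokurov connectedness theorem (Theorem \ref{connected}). Everything else is proved below.

\medskip
\noindent{\bf Sketch of the proof.}
We compare two valuations $v,w\in\Val_{X,x}$ by means of
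\[
\delta(v,w)\coloneqq\sup_{0\neq f\in\fm}\frac{|v(f)-w(f)|}{v(f)+w(f)}.
\]
When $\delta(v,w)$ is small, the ratio $v/w$ is uniformly close to $1$, and so the two volumes are close. The Main Theorem comes from the following inequality.

\begin{theorem}\label{stability}
If $v,w\in\Val_{X,x}$ satisfy $A(v)=A(w)=1$, then
\[
\vol(v)+\vol(w)-2\la\;\geq\;\la\cdot\delta(v,w)^{n+1}.
\]
\end{theorem}

Since $\la>0$, a minimizing sequence with log discrepancy one is therefore Cauchy with respect to $\delta$. Its limit is the minimizer.

To prove Theorem \ref{stability}, we consider the ideals $\fc_t$ generated by the functions $f$ with $v(f)+w(f)\geq 2t$. They satisfy $\lct(\fc_t)\leq 1/t$, which forces $\vol(\cb)\geq\la$. On the other hand, counting in a basis adapted to both $v$ and $w$ shows that $2\vol(\cb)\leq\vol(v)+\vol(w)$. If $v(f)\neq w(f)$ for a single function $f$, then the multiples of the powers of $f$ produce an explicit gap in this count.

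Several of these ideas are borrowed. The filtration $\cb$ and the bound on its log canonical threshold are due to Xu and Zhuang \cite{XZ}, who also use bases adapted to two filtrations, following \cite{AZ}. The closest earlier work is \cite{BLQ}. There $\cb$ is the midpoint of a geodesic, the volume is shown to be convex along geodesics, and uniqueness is deduced from the equality case together with the bound of Xu and Zhuang and a formula of Liu \cite{Liu}. The idea of detecting $v\neq w$ through the powers of one function goes back to \cite[Proposition 2.7]{LX}. Metrics on spaces of filtrations, motivated by local volumes, are studied in \cite{Qi}. What is new here, to our knowledge, is the explicit remainder term in Proposition \ref{convex} and its use to construct the minimizer.

\medskip
\noindent{\bf Structure of the Paper:}
Section \ref{s:prelim} fixes notation and states the results that we quote. We bound $\vol(\cb)$ from below in Section \ref{s:mid} and from above in Section \ref{s:convex}. Section \ref{s:main} deduces Theorem \ref{stability} and the Main Theorem. Two known facts are needed along the way, and the appendices give short direct proofs of them. Appendix \ref{a:split} treats a special case of the summation formula for multiplier ideals, and Appendix \ref{a:pos} shows that $\la>0$.

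\section{Preliminaries}\label{s:prelim}

\noindent{\bf Conventions}:
The ground field $k$ is algebraically closed of characteristic zero, and it may be countable. A \emph{pair} $(X,B)$ consists of a normal variety $X$ and an effective $\QQ$-divisor $B$ such that $K_X+B$ is $\QQ$-Cartier. We keep the notation $(X,\Delta)$, $x$, $n$, $R$, $\fm$, and $\la$ from the introduction. All our questions are local at $x$, so we take $X$ to be affine and shrink it around $x$ when convenient. We write $\ell$ for the length of an $R$-module, which in our setting is its dimension over $k$. For $a\in\RR$ we put $a_+\coloneqq\max\{a,0\}$.

\subsection{Real Valuations}
The elements of $\Val_{X,x}$ are the valuations $v\colon K(X)^\times\to\RR$ that are nonnegative on $R$ and positive on $\fm$, with the convention $v(0)=+\infty$. They vanish on the units of $R$. The space $\Val_{X,x}$ carries the topology of pointwise convergence on $K(X)^\times$. Since $\fm$ is finitely generated, $\fa_t(v)$ is $\fm$-primary for every real $t>0$.

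\subsection{Log Discrepancies}
Let $(X,B)$ be a pair and $\pi\colon Y\to X$ a proper birational morphism with $Y$ normal. Define $B_Y$ by $K_Y+B_Y=\pi^\ast(K_X+B)$. The log discrepancy $A_{X,B}(E)$ of a prime divisor $E\subset Y$ is $1$ minus the coefficient of $E$ in $B_Y$. The pair is \emph{klt} if all these numbers are positive.

We abbreviate $A_{X,\Delta}$ to $A$. This function extends from divisors to real valuations by the construction of \cite[Section 5]{JM} and \cite[Theorem 3.1]{BFFU}, and we need two of its standard properties.
\begin{enumerate}
\item[(A1)] The function $A\colon\Val_{X,x}\to\RR\cup\{+\infty\}$ is lower semicontinuous, and $A(cv)=cA(v)$ for $c>0$.
\item[(A2)] Let $G$ be an effective $\QQ$-Cartier $\QQ$-divisor with $\ord_E(G)\leq A(E)$ for every prime divisor $E$ over $X$. Then $v(G)\leq A(v)$ for every $v\in\Val_{X,x}$.
\end{enumerate}
Property (A2) is immediate from the construction. Indeed, $A(v)$ is the supremum of $\sum_i v(E_i)A(E_i)$ over the log resolutions $(Y,\sum_i E_i)$ of $(X,\Delta)$, and $v(G)=\sum_i v(E_i)\ord_{E_i}(G)$ on a log resolution of $(X,\Delta+G)$.

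The hypothesis of (A2) holds whenever $(X,\Delta+G)$ is klt. Taking for $G$ a small multiple of $\dv(f)$, where $0\neq f\in\fm$, we see that $A(v)>0$. Every valuation with finite log discrepancy can therefore be scaled to have log discrepancy one, and
\begin{equation}\label{e:lambda}
\la=\inf\{\vol(v)\mid v\in\Val_{X,x},\ A(v)=1\}.
\end{equation}

\subsection{Log Canonical Thresholds}
Let $(X,B)$ be a pair, $\fa$ a nonzero ideal on $X$, and $\gamma>0$ a rational number. The triple $(X,B,\fa^\gamma)$ is \emph{klt} if $A_{X,B}(E)>\gamma\ord_E(\fa)$ for every prime divisor $E$ over $X$. On a log resolution with $\fa\cdot\cO_Y=\cO_Y(-D)$, this means that all coefficients of $B_Y+\gamma D$ are less than $1$.

We regard an $\fm$-primary ideal $\fa\subset R$ as an ideal on $X$ that vanishes only at $x$. Its \emph{log canonical threshold} is
\[
\lct(\fa)\coloneqq\min_E\frac{A(E)}{\ord_E(\fa)},
\]
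where $E$ runs over the prime divisors over $X$ with center $x$. The minimum is attained on any log resolution, and $(X,\Delta,\fa^\gamma)$ is klt for $\gamma<\lct(\fa)$.

The following standard consequence of Kawamata--Viehweg vanishing is used in Appendix \ref{a:split}.

\begin{theorem}[{Koll\'ar--Shokurov, \cite[Theorem 5.48]{KM}}]\label{connected}
Let $\pi\colon Y\to X$ be a proper birational morphism with $Y$ smooth and $X$ normal. Let $\Gamma$ be a $\QQ$-divisor on $Y$ with simple normal crossing support such that $\pi_\ast\Gamma$ is effective and $-(K_Y+\Gamma)$ is $\pi$-nef. Then the union of the components of $\Gamma$ with coefficient at least $1$ is connected in a neighborhood of every fiber of $\pi$.
\end{theorem}

\subsection{Volumes}
By a \emph{filtration} we mean a decreasing family $\ab=\{\fa_t\}_{t\in\RR_{>0}}$ of $\fm$-primary ideals with $\fa_s\fa_t\subseteq\fa_{s+t}$. The valuation ideals of $v\in\Val_{X,x}$ form a filtration $\ab(v)$. We write $\hs(\fa)=\lim_{p\to\infty}n!\,\ell(R/\fa^p)/p^n$ for the Hilbert--Samuel multiplicity.

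\begin{theorem}[{\cite[Theorem 3.8]{LM}, \cite[Theorem 6.5]{Cut}}]\label{volmult}
For every filtration $\ab$, the following limits over $m\in\NN$ exist, are finite, and agree:
\[
\vol(\ab)\coloneqq\lim_{m\to\infty}\frac{\ell(R/\fa_m)}{m^n/n!}=\lim_{m\to\infty}\frac{\hs(\fa_m)}{m^n}.
\]
\end{theorem}

As $\ell(R/\fa_t)$ is monotone in $t$, the first limit may also be taken over the reals. Integrating, we get
\begin{equation}\label{e:integral}
\vol(\ab)=\lim_{t\to\infty}\frac{(n+1)!}{t^{n+1}}\int_0^t\ell(R/\fa_s)\,ds.
\end{equation}
By definition $\vol(v)=\vol(\ab(v))$. Since $\Val_{X,x}$ contains divisorial valuations, $\la$ is finite.

\section{The Midpoint of Two Valuations}\label{s:mid}

The \emph{midpoint} of $v,w\in\Val_{X,x}$ is the family $\cb$ of ideals
\[
\fc_t\coloneqq\big(f\in R\mid v(f)+w(f)\geq 2t\big),\qquad t>0.
\]
We have $\fa_t(v)\cap\fa_t(w)\subseteq\fc_t\subseteq\fm$, and multiplying generators shows that $\fc_s\fc_t\subseteq\fc_{s+t}$. Thus $\cb$ is a filtration.

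The function $v+w$ need not be a valuation, so we control it only on the generators of $\fc_t$. The next lemma, which is proved in Appendix \ref{a:split}, shows that this is enough.

\begin{lemma}\label{split}
Let $(X,B)$ be a pair, let $\fa$ be the ideal generated by nonzero functions $f_1,\ldots,f_r\in\cO_X(X)$, and let $\gamma\in\QQ_{>0}$. If $(X,B,\fa^\gamma)$ is klt near $x$, then there are $\gamma_1,\ldots,\gamma_r\in\QQ_{>0}$ with sum $\gamma$ such that $(X,B+\sum_j\gamma_j\dv(f_j))$ is klt near $x$.
\end{lemma}

\begin{proposition}\label{lower}
If $v,w\in\Val_{X,x}$ satisfy $A(v)=A(w)=1$, then their midpoint satisfies $\vol(\cb)\geq\la$.
\end{proposition}

The first half of the proof is a case of \cite[Theorem 3.11]{XZ}, and the second half is the argument of \cite[Theorem 27]{Liu}.

\begin{proof}
Fix an integer $m\geq1$. Choose nonzero generators $f_1,\ldots,f_r$ of $\fc_m$ with $v(f_j)+w(f_j)\geq 2m$, and a rational number $0<\gamma<\lct(\fc_m)$. By Lemma \ref{split}, after shrinking $X$ there is a divisor $G=\sum_j\gamma_j\dv(f_j)$, with $\gamma_j>0$ and $\sum_j\gamma_j=\gamma$, such that $(X,\Delta+G)$ is klt. By (A2),
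\[
2m\gamma\leq\sum_j\gamma_j\big(v(f_j)+w(f_j)\big)=v(G)+w(G)\leq A(v)+A(w)=2.
\]
Hence $\lct(\fc_m)\leq 1/m$.

Let $E$ be a divisor computing $\lct(\fc_m)$, and set $u\coloneqq A(E)^{-1}\ord_E\in\Val_{X,x}$. Then $A(u)=1$ and $u\geq m$ on $\fc_m$, so $\fc_m^p\subseteq\fa_{mp}(u)$ for all $p\geq1$. Comparing colengths gives
\[
\la\leq\vol(u)\leq\frac{\hs(\fc_m)}{m^n}.
\]
Now let $m\to\infty$ and apply Theorem \ref{volmult}.
\end{proof}

\section{A Convexity Estimate for Volumes}\label{s:convex}

The klt condition plays no role in this section. We begin with a familiar fact from linear algebra.

\begin{lemma}\label{basis}
Let $V=F_0\supseteq\cdots\supseteq F_a=0$ and $V=G_0\supseteq\cdots\supseteq G_b=0$ be two chains of subspaces of a finite-dimensional vector space. Then $V$ has a basis such that each $F_i$ and each $G_j$ is spanned by the basis vectors it contains.
\end{lemma}

\begin{proof}
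Put $V_{i,j}=F_i\cap G_j$ and $d_{i,j}=\dim V_{i,j}$. For $i<a$ and $j<b$, choose a complement $W_{i,j}$ of $V_{i+1,j}+V_{i,j+1}$ in $V_{i,j}$. By descending induction, $V_{i,j}=\sum_{i'\geq i,\,j'\geq j}W_{i',j'}$. The numbers $\dim W_{i,j}=d_{i,j}-d_{i+1,j}-d_{i,j+1}+d_{i+1,j+1}$ add up to $\dim V$, so $V=\bigoplus W_{i,j}$. Take the union of bases of the $W_{i,j}$.
\end{proof}

\begin{proposition}\label{convex}
Let $\cb$ be the midpoint of $v,w\in\Val_{X,x}$. If $0\neq f\in\fm$ and $w(f)\geq v(f)$, then
\[
\vol(v)+\vol(w)-2\vol(\cb)\;\geq\;\vol(v)\left(\frac{w(f)-v(f)}{w(f)+v(f)}\right)^{n+1}.
\]
\end{proposition}

\begin{proof}
Write $v(f)=t-h$ and $w(f)=t+h$, so that $0\leq h<t$. Put $L_v(\tau)\coloneqq\int_0^\tau\ell(R/\fa_s(v))\,ds$, and define $L_w$ and $L_\fc$ in the same way from $\ab(w)$ and $\cb$. We will show that
\begin{equation}\label{e:finite}
L_v(t)+L_w(t)-2L_\fc(t)\geq L_v(h).
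\end{equation}
This suffices. Indeed, replacing $f$ by $f^m$ gives \eqref{e:finite} with $(mt,mh)$ in place of $(t,h)$. Multiplying by $(n+1)!/(mt)^{n+1}$ and letting $m\to\infty$, we obtain the proposition from \eqref{e:integral}.

Let $I=\fa_{2t}(v)\cap\fa_{2t}(w)$. For $0<s\leq 2t$, the subspaces $\fa_s(v)/I$ and $\fa_s(w)/I$ form two finite chains in $R/I$. Choose $g_1,\ldots,g_N\in R$ whose classes form a basis of $R/I$ as in Lemma \ref{basis}, and set
\[
p_j\coloneqq v(g_j),\qquad q_j\coloneqq w(g_j),\qquad \mu_j\coloneqq\big(\min\{t-p_j,\;q_j-t\}\big)_+.
\]
For $0<s\leq2t$, the space $\fa_s(v)/I$ is then spanned by the $g_j$ with $p_j\geq s$, and $\fa_s(w)/I$ by the $g_j$ with $q_j\geq s$. Inequality \eqref{e:finite} follows from two claims.

\medskip
\noindent{\bf Claim 1:} $L_v(t)+L_w(t)-2L_\fc(t)\geq\sum_j\mu_j$.

Let $0<s\leq t$. The ideal $\fc_s$ contains $I$, as well as every $g_j$ with $p_j+q_j\geq2s$. Therefore
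\[
\ell(R/\fa_s(v))=\#\{j\mid p_j<s\},\quad
\ell(R/\fa_s(w))=\#\{j\mid q_j<s\},\quad
\ell(R/\fc_s)\leq\#\{j\mid p_j+q_j<2s\}.
\]
Integrating over $0<s\leq t$ gives
\[
L_v(t)+L_w(t)-2L_\fc(t)\geq\sum_j\Big((t-p_j)_++(t-q_j)_+-(2t-p_j-q_j)_+\Big).
\]
Each summand is nonnegative, since $(a+b)_+\leq a_++b_+$. If $\mu_j>0$, then $a=t-p_j$ and $b=q_j-t$ are both positive, and the $j$-th summand equals $a-(a-b)_+=\min\{a,b\}=\mu_j$. This proves Claim 1.

\medskip
\noindent{\bf Claim 2:} $\sum_j\mu_j\geq L_v(h)$.

Let $0<s<h$. Since $v(f)=t-h$, multiplication by $f$ induces an injection
\[
R/\fa_{h-s}(v)\hookrightarrow R/\fa_{t-s}(v).
\]
Since $w(f)\geq t+s$, its image lies in the image of $\fa_{t+s}(w)$ in $R/\fa_{t-s}(v)$. The latter space is spanned by the classes of the $g_j$ with $q_j\geq t+s$ and $p_j<t-s$, and every such index satisfies $\mu_j\geq s$. Hence
\[
\ell(R/\fa_{h-s}(v))\leq\#\{j\mid\mu_j\geq s\}.
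\]
Integrating over $0<s<h$ proves Claim 2.
\end{proof}

\section{Proof of the Main Theorem}\label{s:main}

\begin{proof}[Proof of Theorem \ref{stability}]
Let $\cb$ be the midpoint of $v$ and $w$, and let $0\neq f\in\fm$. By symmetry we may assume that $w(f)\geq v(f)$. We have $\vol(\cb)\geq\la$ by Proposition \ref{lower}, and $\vol(v)\geq\la$ by \eqref{e:lambda}. Proposition \ref{convex} now gives
\[
\vol(v)+\vol(w)-2\la\geq\la\left(\frac{|v(f)-w(f)|}{v(f)+w(f)}\right)^{n+1}.
\]
Take the supremum over $f$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By \eqref{e:lambda}, there are $v_i\in\Val_{X,x}$ with $A(v_i)=1$ and $\vol(v_i)\to\la$. Since $\la>0$ (Proposition \ref{positive}), Theorem \ref{stability} shows that $\delta(v_i,v_j)\to0$ as $i,j\to\infty$. Given $\kappa>1$, we may thus choose $i_0$ so that $\delta(v_i,v_j)\leq(\kappa-1)/(\kappa+1)$ for $i,j\geq i_0$. In other words,
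\begin{equation}\label{e:cauchy}
v_i(f)\leq\kappa\,v_j(f)\qquad\text{for all }f\in R\text{ and }i,j\geq i_0.
\end{equation}

For $0\neq f\in\fm$, it follows that the sequence $\log v_i(f)$ is Cauchy. Hence
\[
v^\ast(f)\coloneqq\lim_{i\to\infty}v_i(f)
\]
exists and lies in $(0,+\infty)$. For a unit $f\in R$ the limit is $0$. The valuation axioms pass to the limit, so $v^\ast$ extends to an element of $\Val_{X,x}$, and $v_i\to v^\ast$ pointwise on $K(X)^\times$. By (A1), we have $A(v^\ast)\leq1$.

Letting $j\to\infty$ in \eqref{e:cauchy} gives $v_i\leq\kappa v^\ast$ on $R$ for $i\geq i_0$. Thus $\fa_{\kappa t}(v_i)\subseteq\fa_t(v^\ast)$ for all $t>0$, and so $\vol(v^\ast)\leq\kappa^n\vol(v_i)$. Letting $i\to\infty$ and then $\kappa\to1$, we get $\vol(v^\ast)\leq\la$. Therefore $\nvol(v^\ast)\leq\la$, and $v^\ast$ is a minimizer.

Finally, let $v$ and $w$ be two minimizers, scaled so that $A(v)=A(w)=1$. Theorem \ref{stability} gives $\delta(v,w)=0$, which means that $v=w$.
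\end{proof}

\begin{remark}
The uniformity in $f$ of \eqref{e:cauchy} is essential, because $\nvol$ can jump up under pointwise limits. On $\mathbb{A}^3$, let $v$ be the monomial valuation with weights $(1,1,2)$ in coordinates $(z_1,z_2,z_3)$. For $c\in k$, let $w_c$ be the monomial valuation with weights $(1,2,2)$ in the coordinates $(z_1,z_2-cz_1,z_3)$. For a nonzero polynomial $f$, we have $w_c(f)=v(f)$ unless $z_2-cz_1$ divides the $v$-initial form of $f$. So $w_c\to v$ along any sequence of distinct values of $c$, while $\nvol(w_c)=125/4<32=\nvol(v)$.
\end{remark}

\appendix

\section{From Ideals to Divisors}\label{a:split}

Lemma \ref{split} is a consequence of the summation formula for multiplier ideals, which is due to Musta\c{t}\u{a} \cite{Mus}, Takagi \cite{Tak}, and Jow and Miller \cite{JowM}. We prove it directly from the connectedness theorem.

\begin{proof}[Proof of Lemma \ref{split}]
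We use induction on $r$, allowing $B$ to vary. The case $r=1$ is trivial. For $r\geq2$, put $\fb=(f_2,\ldots,f_r)$. It suffices to find a rational number $s\in(0,\gamma)$ such that
\begin{equation}\label{e:triple}
\big(X,\;B+s\dv(f_1),\;\fb^{\gamma-s}\big)
\end{equation}
is klt near $x$, since the induction hypothesis then applies to this triple.

Let $\pi\colon Y\to X$ be a common log resolution of $(X,B)$, $\fa$, $(f_1)$, and $\fb$. Write
\[
\fa\cdot\cO_Y=\cO_Y(-D),\qquad f_1\cdot\cO_Y=\cO_Y(-D-P),\qquad\fb\cdot\cO_Y=\cO_Y(-D-Q).
\]
Since $\fa=(f_1)+\fb$, the divisors $P$ and $Q$ are effective and have disjoint supports. After shrinking $X$, we may assume that all coefficients of $B_Y+\gamma D$ are less than $1$, and that every component of $P+Q$ meets $\pi^{-1}(x)$. For rational $s\in(0,\gamma)$, set
\[
\Gamma_s\coloneqq B_Y+s(D+P)+(\gamma-s)(D+Q)=(B_Y+\gamma D)+sP+(\gamma-s)Q.
\]
The triple \eqref{e:triple} is klt if all coefficients of $\Gamma_s$ are less than $1$. Note that Theorem \ref{connected} applies to $\Gamma_s$. Indeed, $\pi_\ast\Gamma_s\geq B\geq0$, the divisor $K_Y+B_Y$ is a pullback from $X$, and the line bundles $\cO_Y(-D-P)$ and $\cO_Y(-D-Q)$ are globally generated.

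Only components of $P$ or of $Q$ can have coefficient at least $1$ in $\Gamma_s$. This happens for some component of $P$ exactly when $s\geq\alpha$, and for some component of $Q$ exactly when $s\leq\beta$. Here $\alpha>0$ is rational or $+\infty$, and $\beta<\gamma$ is rational or $-\infty$.

Suppose that $\alpha\leq\beta$. Then $s=\alpha$ is a rational number in $(0,\gamma)$ for which both things happen. As $\Supp P$ and $\Supp Q$ are disjoint, this contradicts Theorem \ref{connected} along $\pi^{-1}(x)$. Hence $\beta<\alpha$, and any rational $s$ with $\max\{\beta,0\}<s<\min\{\alpha,\gamma\}$ has the required property.
\end{proof}

\section{Positivity of the Infimum}\label{a:pos}

Li deduced the next statement from his Izumi-type inequality \cite[Theorem 1.2]{Li}. For our purposes it is enough to bound the values of a valuation on polynomials in terms of their degree. We do so by repeated differentiation, a device of Tougeron that also appears in \cite[Section 3]{Li}.

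\begin{proposition}\label{positive}
We have $\la>0$.
\end{proposition}

\begin{proof}
Choose algebraically independent $z_1,\ldots,z_n\in\cO_X(X)$. The form $\omega=dz_1\wedge\cdots\wedge dz_n$ is nonzero, since $k$ has characteristic zero. We use it to define the canonical divisors of $X$ and of all its birational models. Then $G\coloneqq K_X+\Delta$ is effective and $\QQ$-Cartier, and
\[
A(E)=1+\ord_E(\omega)-\ord_E(G)
\]
for every prime divisor $E$ over $X$. Choose $\epsilon\in\QQ_{>0}$ such that $(X,\Delta+\epsilon G)$ is klt, and put $C=1+1/\epsilon$. Since $\epsilon\ord_E(G)\leq A(E)$, we have
\[
1+\ord_E(\omega)\leq C\cdot A(E)\qquad\text{for all }E.
\]

Let $0\neq g\in k[z_1,\ldots,z_n]$. At the generic point of $E$, the forms $dz_i$ are regular, and $dg$ vanishes to order at least $\ord_E(g)-1$. Replacing the factor $dz_j$ of $\omega$ by $dg$ produces the form $(\partial g/\partial z_j)\,\omega$. Hence
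\[
\ord_E(g)\leq\ord_E(\partial g/\partial z_j)+\ord_E(\omega)+1\leq\ord_E(\partial g/\partial z_j)+C\cdot A(E).
\]
Fix an integer $d\geq1$. If $\deg g\leq d$, then some partial derivative of $g$ of order at most $d$ is a nonzero constant. Iterating the last inequality gives $\ord_E(g)\leq dC\cdot A(E)$ for all $E$.

Now let $v\in\Val_{X,x}$ with $A(v)=1$. Applying (A2) to $\frac{1}{dC}\dv(g)$, we see that $v(g)\leq dC$ for every nonzero polynomial $g$ of degree at most $d$. The space of polynomials of degree at most $d$ therefore injects into $R/\fa_{dC+1}(v)$, and
\[
\ell\big(R/\fa_{dC+1}(v)\big)\geq\binom{d+n}{n}\geq\frac{d^n}{n!}.
\]
Letting $d\to\infty$ gives $\vol(v)\geq C^{-n}$. By \eqref{e:lambda}, $\la\geq C^{-n}$.
\end{proof}

\end{document}
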